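\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Movb}{\overline{\operatorname{Mov}}}
\newcommand{\Effb}{\overline{\operatorname{Eff}}}

\title{On blowups along very general space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

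\begin{document}

\begin{abstract}
Let $C\subset\PP^3$ be a very general Brill--Noether curve of genus $g$ and sufficiently large degree $d\ge\frac34g+7$, for instance a very general rational curve of large degree. Let $\tau$ be the largest root of $t^3-3dt+4d+2g-2$. We prove the analogue of Nagata's conjecture for $C$: a surface with multiplicity $m$ along $C$ has degree greater than $\tau m$. This determines the nef, movable and effective cones of the blowup of $\PP^3$ along $C$, and shows that the blowup is not a Mori Dream Space.
\end{abstract}

\maketitle

\section{Introduction}

The birational geometry of a Mori Dream Space, in the sense of Hu and Keel \cite{HK}, is described by finitely many rational cones of divisors. Among the simplest varieties for which these cones are unknown are the blowups $X\to\PP^3$ along smooth curves $C$. They have Picard rank $2$, with basis the hyperplane class $H$ and the exceptional divisor $E$, so each cone is determined by one number.

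Blanc and Lamy \cite{BL} classified the curves for which $X$ is weak Fano. Cutkosky \cite{Cu} and K\"uronya \cite{Ku} obtained irrational cones from curves on special quartics. The general question of when $X$ is a Mori Dream Space was taken up by Duarte Guerreiro and Zikas \cite{DZ}. Their answer is positive for complete and almost complete intersections and for curves on surfaces of degree at most $3$. It is negative for many curves on quartics, and for curves obtained from a sufficiently general curve by a linkage of high degree.

In all these cases one works with a few distinguished surfaces containing $C$. Such surfaces are not available for the basic examples of space curves: rational curves of large degree and, more generally, \emph{Brill--Noether curves}, that is, general curves embedded by general linear series. Here the only evident constraint is numerical. If $C$ has degree $d$ and genus $g$, then
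\[
(tH-E)^3=t^3-3dt+4d+2g-2 .
\]
For large $d$, let $\tau(d,g)\sim\sqrt{3d}$ be the largest root of this cubic. One may hope that there are no unexpected surfaces singular along $C$, so that the effective cone ends at $\tau(d,g)$. For points in the plane the corresponding statement is Nagata's conjecture, recently proved by OpenAI \cite{OA1} together with versions for many points on any polarized variety \cite{OA2,OA3}. For unions of many lines it was conjectured in \cite{DHST}. We prove it for connected curves.

\begin{introtheorem}[Theorem \ref{thm:nagata}]\label{thm:A}
There is an integer $d_0$ with the following property. Let $C\subset\PP^3$ be a very general Brill--Noether curve of genus $g\ge0$ and degree $d\ge\max\{d_0,\frac34g+7\}$. Then every surface with multiplicity at least $m\geq 1$ along $C$ has degree strictly greater than $m\,\tau(d,g)$.
\end{introtheorem}

\begin{introtheorem}[Theorem \ref{thm:cones}]\label{thm:B}
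Let $X$ be the blowup of $\PP^3$ along such a curve, and put $\tau=\tau(d,g)$. Then
\[
\Nef(X)=\Movb(X)=\langle H,\tau H-E\rangle,\qquad \Effb(X)=\langle E,\tau H-E\rangle,
\]
and the ray of $\tau H-E$ contains no nonzero effective divisor. In particular $X$ is not a Mori Dream Space.
\end{introtheorem}

Brill--Noether curves exist exactly when $d\ge\frac34g+3$. Thus, apart from finitely many pairs $(g,d)$, the theorems cover all degrees but the four smallest in each genus. Those four remain open, and we have not computed $d_0$. The theorems also give the Seshadri constant, the Waldschmidt constant and the asymptotic regularity of $C$. For fixed $g$ and large $d$ these are cubic irrationalities (Corollary \ref{cor:invariants}). To our knowledge, neither the cones nor the failure of Mori dreamness were known for general rational curves of large degree.

The proof moves part of the curve into a quadric and lowers $\tau$ by two, as in the work of Hartshorne and Hirschowitz \cite{HH,Hi}. To reach the exact value of $\tau$, no condition may be wasted at any step. We achieve this by sharing two lines between consecutive steps, in real proportions. Each step also leaves behind isolated fat points, which come from embedded points of the limit curve. In the end only fat points remain, and there we use the method of \cite{OA2,OA3}.

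The paper is organized as follows. Section \ref{sec:prelim} collects facts on Brill--Noether curves and on limits of vanishing conditions. Section \ref{sec:interp} contains the interpolation statements that we need. In Section \ref{sec:main} we formulate the inductive step and deduce both theorems from it. Its proof is the most technical part and is left to Section \ref{sec:step}.

\subsection*{Notations and Conventions}
The ground field is $\CC$. \emph{Very general} means outside a countable union of proper closed subsets. We write $\rho(d,g)=4d-3g-12$ and $a_+=\max\{a,0\}$. In the proof of Theorem \ref{thm:A}, the constants implicit in $O(\cdot)$ and in the word ``large'' do not depend on $d$, $g$ or $m$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Brill--Noether curves}

If $\rho(d,g)\ge0$, the space of stable maps to $\PP^3$ has a unique component which dominates $\overline M_g$ and whose general member is a nondegenerate embedding. Its members are called \emph{Brill--Noether curves}. A nondegenerate stable map $C\to\PP^3$ with $H^1(T_{\PP^3}|_C)=0$ is a Brill--Noether curve, because it follows every deformation of $C$.

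\begin{theorem}[Larson \cite{La1,La2}]\label{thm:larson}
Let $C$ be a general Brill--Noether curve of degree $d\ge9$.
\begin{enumerate}
\item $H^0(N_C(-2))=H^1(N_C(-2))=0$. Hence $C$ meets a given smooth quadric in $2d$ general points, and can be passed through $2d$ general points of $\PP^3$.
\item $H^1(T_{\PP^3}|_C(-\Gamma))=0$ for a general effective divisor $\Gamma$ with $3\deg\Gamma\le\rho(d,g)+15$.
\end{enumerate}
\end{theorem}

The next lemma is a variant of the gluing results of \cite{La3}.

\begin{lemma}\label{lem:glue}
Let $Y$ and $C'$ be Brill--Noether curves, with $Y$ unramified, marked at $\nu\ge1$ smooth points $\Gamma$ that have the same images in $\PP^3$. Assume that
\[
H^1(N_Y(-\Gamma))=0,\quad 3(\nu-4)\le\rho(Y)+15,\quad \rho(C')\ge16,\quad \deg C'\ge\nu+13 .
\]
Then $C'\cup_\Gamma Y$ is a Brill--Noether curve. It remains one after attaching lines at one point each.
\end{lemma}

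\begin{proof}
Let $\mathcal A\ni C'$ and $\mathcal B\ni Y$ be the irreducible spaces of marked Brill--Noether curves. They map to $U=(\PP^3)^\nu$. Put $k=\min\{4,\nu-1\}$. Let $\mathcal A^0\subset\mathcal A$ consist of the unions of a general Brill--Noether curve $C''$ with $k$ lines, each line attached at one point and carrying one marking. By Theorem \ref{thm:larson}(1), $\mathcal A^0$ dominates $U$.

Since $\mathcal B\to U$ is smooth at $Y$, a component $W$ of $\mathcal A\times_U\mathcal B$ through $(C',Y)$ dominates $\mathcal A$, hence $U$. Monodromy is transitive on the components of a general fibre of $\mathcal A$, and of $\mathcal B$. So $W$ contains a pair formed by a general member of $\mathcal A^0$ and a general member of $\mathcal B$. On their union $T_{\PP^3}$ has no $H^1$, by Theorem \ref{thm:larson}(2) and the vanishing of $H^1(T_{\PP^3}|_L(-2))$ for a line $L$. Thus $W$ consists of Brill--Noether curves. Attaching a line at one point preserves this vanishing.
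\end{proof}

\subsection{Weighted vanishing conditions}

Except in Subsection \ref{sub:cones}, an integer $m\ge1$ is fixed from now on.

\begin{definition}
A \emph{simplex} $\Delta(a_1,\dots,a_n)$ is a system of local coordinates $u_1,\dots,u_n$ at a point, together with positive real numbers $a_i$. Its \emph{mass} is $\prod a_i$. The \emph{order} of a function on it is the minimum of $\sum e_i/a_i$ over the monomials $u^e$ of the function. The function \emph{vanishes} on the simplex if its order is at least $m$.

The simplex $\Delta(c,1,\dots,1)$ is a \emph{fat point} if $c=1$. It is a \emph{bead} if $c\le1$; the condition then depends only on the centre and on the hypersurface $u_1=0$, called its \emph{face}. It is a \emph{rod} if $c\ge1$; the condition then depends only on the centre and on the curve $u_2=\dots=u_n=0$. A bead of mass $0$ imposes no condition.
\end{definition}

On a threefold we also impose $\Delta(c,1)$ \emph{along a curve}, meaning in the transverse directions at its general point. A finite-dimensional space of functions or sections \emph{admits} a collection of conditions if some nonzero element satisfies all of them.

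Admitting is a closed property. So a space that admits the general member of an irreducible family admits every member, including members defined over a larger field. We use the algebraically closed valued field $K=\CC((t^{\RR}))$ of Hahn series. The \emph{reduction} of a nonzero polynomial over $K$ is obtained by dividing by a coefficient of least valuation and setting $t=0$. Vanishing conditions pass to the reduction whenever their coordinates reduce to coordinates.

\begin{lemma}\label{lem:merge}\leavevmode
\begin{enumerate}
\item Suppose that, for all small $\epsilon\neq0$, a space admits $\Delta(c,a,b)$ at the origin together with $\Delta(c',a,b)$ at $(\epsilon,0,0)$, in the same coordinates. Then it admits $\Delta(c+c',a,b)$. In particular, a bead and one or more general fat points can be \emph{merged} into a rod of the same total mass, along any smooth curve through the centre of the bead. The same holds in dimension two.
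\item Let $F_\epsilon(x,y,s)$ be polynomials of degree at most $m$ in $s$, converging to $F_0$. Suppose that $F_\epsilon$ vanishes on three fat points $(\epsilon p_i,s_i(\epsilon))$, where the $p_i\in\CC^2$ are not collinear and the $s_i(0)$ are distinct. Then $F_0$ has multiplicity at least $m$ along $x=y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), expand in $u_2,u_3$. The orders of vanishing of each coefficient at $u_1=0$ and $u_1=\epsilon$ add up in the limit. For a bead, first use a curve transverse to its face, and then specialize the curve.

For (2), suppose that the multiplicity is $r<m$. The lowest-order term in $\epsilon$ of $F_\epsilon(\epsilon x,\epsilon y,s)$ has degree at most $r$ in $x,y$ and vanishes on the fat points $(p_i,s_i(0))$. Write it as a form of degree $r$ in homogeneous coordinates $u$ for which the $p_i$ are the coordinate points. The coefficient of $u^e$ vanishes at $s_i(0)$ to order at least $m-r+e_i$. These orders add up to $3m-2r>m$, a contradiction.
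\end{proof}

The next lemma cuts a fat point into two beads. Letting a point approach a divisor at a chosen speed is an idea from the differential Horace method \cite{AH,Ev}.

\begin{lemma}\label{lem:split}
Let $0\ne f\in K[y_1,\dots,y_n,z]$. Let $v_r(f)$ be the least valuation of a coefficient of $f(y,t^rz)$, and let $f_r$ be the reduction of that polynomial.
\begin{enumerate}
\item If $v_1(f)-v_0(f)\ge m$, then $z^m$ divides $f_0$.
\item If $v_1(f)-v_0(f)\le m$, then $f_1$ has degree at most $m$ in $z$.
\end{enumerate}
Suppose moreover that $f$ vanishes on a fat point $(y_0,z_0)$, with $y_0$ integral and $\val z_0=w\in(0,1)$. In case (1), $f_0/z^m$ vanishes on the bead of mass $1-w$ at $(\bar y_0,0)$ with face $z=0$. In case (2), $f_1/z^m$ vanishes on the bead of mass $w$ at $(\bar y_0,\infty)$ with face $z=\infty$.
\end{lemma}

\begin{proof}
The function $r\mapsto v_r(f)$ is concave. Its right slope at $0$ is the order of $f_0$ in $z$, and its left slope at $1$ is the degree of $f_1$ in $z$. This gives (1) and (2).

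We may assume that $y_0=0$. Let $h(z)$ be the coefficient in $f$ of a monomial $y^J$ of degree $j<m$. It has a root of multiplicity at least $m-j$ at $z_0$, so the slope of $v_r(h)$ drops by at least $m-j$ at $r=w$. If $y^Jz^k$ occurs in $f_0$, then
\[
v_1(f)\le v_1(h)\le v_0(f)+k-(1-w)(m-j),
\]
so $k-m\ge(1-w)(m-j)$ in case (1). If it occurs in $f_1$, then $v_0(f)\le v_0(h)\le v_1(f)-k-w(m-j)$, so $m-k\ge w(m-j)$ in case (2).
\end{proof}

\section{Interpolation with real weights}\label{sec:interp}

\subsection{Reshaping simplices}

The idea of this subsection, a nodal curve followed by a lattice compression, is due to OpenAI \cite{OA2,OA3}; see Ito's account \cite[Proposition 8.1]{Ito}. Our use of an annulus follows Bruce \cite{Br}. We give proofs because we need the statements for a fixed $m$ and for rectangles.

\begin{proposition}\label{prop:nodal}
Let $\Omega$ be the triangle with vertices $0,(a,0),(0,b)$, where $a,b\ge4$, and put $\Delta=\Delta(1,ab)$. Alternatively, let $\Omega=[0,a]\times[0,b]$, where $a\ge b$, and put $\Delta=\Delta(b/2,4a)$. Fix $r\ge0$. For general coordinates at the origin, no nonzero polynomial with exponents in $r\Omega$ has order greater than $r$ on $\Delta$.
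\end{proposition}

\begin{proof}
Assume $r>0$. The space $V$ of these polynomials is translation invariant, so it suffices to find good coordinates at one point over $K$. Put $\lambda_0=2(a+b)$. For the triangle put $T=ab/\lambda_0\geq1$ and $\lambda(k)=\lambda_0(1-k/T)$. For the rectangle put $T=b/2$ and $\lambda(k)=\lambda_0-8k$. For $0<u<1$, the polygon
\[
\Omega_u=\{(i,k): 0\le k\le T,\ -u\lambda(k)\le i\le(1-u)\lambda(k)\}
\]
has the same area as $\Omega$.

Let $G$ be a general polynomial of bidegree $(2,2)$ with a node at the origin. Write $G=\xi\eta$ in formal coordinates, and put $z=G-t$. If $z^kf\in V\otimes K$ and $z\nmid f$, then $k\le rT$, and by B\'ezout $f$ has at most $L=r\lambda(k/r)$ zeros on the curve $z=0$. Consider the valuation of $f$ on the circle $\val\xi=w$ of this curve. It is a concave function of $w\in(0,1)$ whose slope drops by at most $L$ in total. Its limits at $0$ and $1$ agree, because $G$ is irreducible. Hence its slopes at $w=u$ lie in $[-uL,(1-u)L]$. So do the exponents of the reduction of $f|_{z=0}$ after the substitution $\xi\mapsto t^u\xi$.

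Choose a basis of $V\otimes K$ adapted to the powers of $z$, such that for each $k$ these reductions are linearly independent. Substitute $(\xi,z)\mapsto(t^u\xi,t^Nz)$ with $N\gg0$. The basis reduces to independent Laurent polynomials with exponents in $r\Omega_u$. By semicontinuity it suffices to treat these, at the point $(1,1)$.

Suppose that the lattice length of the chords of $\Omega_u$ in a direction $(p,1)$, with $p\in\ZZ$, rises linearly from $0$ to $l$ and falls linearly back to $0$. Let $W$ be the width of $\Omega_u$ for the function $i-pk$, so that $lW=2\operatorname{area}\Omega$. If $(\xi^pz-1)^jf$ has exponents in $r\Omega_u$, then those of $f(\xi,\xi^{-p})$ lie in an interval of length $(r-j/l)W$. Taking $j$ maximal shows that the order on $\Delta(l,W)$, in the coordinates $(\xi^pz-1,\xi-1)$, is at most $r$.

For the triangle, choose $p$ and $u$ with $(1-u)\lambda_0+pT=ab$. This is possible because $\lambda_0>T$. Then $pT\geq u\lambda_0$, so $W=ab$ and $l=1$. For the rectangle, choose $u$ so that $p=\lambda(T)/T+8u$ is an integer. Then $(p,1)$ is the direction of a diagonal of $\Omega_u$, so $l=T$ and $W=4a$.
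\end{proof}

\begin{corollary}\label{cor:reshape}
Let $u,v,w$ be coordinates at a point, and let $a,b\ge4c$. Suppose that a space admits $\Delta(c,ab/c,c')$ in all coordinates of the form $(\xi(u,v),\eta(u,v),w)$. Then it admits $\Delta(a,b,c')$ in all of them. The same holds in dimension two, and with any positive real number in place of $m$.
\end{corollary}

\begin{proof}
Take general $\xi,\eta$ and evaluate them at $(t^{-1/a}u,t^{-1/b}v)$. Let $\sum f_k(u,v)w^k$ vanish on the resulting simplex over $K$, and scale it to have nonzero reduction. Let $r$ be the valuation of $f_k(t^{1/a}u,t^{1/b}v)$. The reduction of this series involves only monomials $u^iv^j$ with $i/a+j/b\le r$, and it has order at least $m-k/c'$ on a general $\Delta(c,ab/c)$. By Proposition \ref{prop:nodal}, $r\ge m-k/c'$. Every monomial in the reduction of $f_k$ itself satisfies $i/a+j/b\ge r$, as required.
\end{proof}

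\begin{remark}\label{rem:gain}
For very general $a_i$ with a given product, no lattice point satisfies $\sum e_i/a_i=m$. Vanishing on $\Delta(a_1,\dots,a_n)$ then implies order at least some $m'>m$.
\end{remark}

\begin{corollary}\label{cor:rectangle}
If $a\ge b\ge40$, polynomials of bidegree at most $(ma,mb)$ do not admit a general rod of mass $2ab$.
\end{corollary}

\begin{proof}
Reshape the rod into $\Delta(c,2ab/c)$ with $c\in(4,5)$ very general. Apply Remark \ref{rem:gain}, and reshape into $\Delta(b/2,4a)$. This contradicts Proposition \ref{prop:nodal}.
\end{proof}

\begin{corollary}\label{cor:points}
Fix $M$, and let $\tau$ be a real number that is large in terms of $M$. Consider at most $M\tau$ beads centred at general points $p_i\in\PP^3$. For each $i$ consider at most $M\tau$ fat points in general position on a smooth surface $S_i\ni p_i$. Add general fat points of $\PP^3$, and suppose that the total mass is $\tau^3$. Then forms of degree $\lfloor m\tau\rfloor$ do not admit these conditions.
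\end{corollary}

\begin{proof}
Suppose that they do, and call the added fat points free. Merge the bead at $p_i$ with one free point. Then merge it with the points on $S_i$ and with $16$ free points moved to $S_i$. This gives a rod along a general curve of $S_i$, of mass $a_i^2$ with $4\le a_i=O(\tau^{1/2})$. Reshape it into $\Delta(1,a_i,a_i)$, where the first coordinate defines $S_i$.

Further free points can be merged and reshaped into $\Delta(c_i,a_i,a_i)$, whenever $c_i\ge4$ and $c_ia_i^2\in\ZZ$. Merging the two simplices gives $\Delta(c_i+1,a_i,a_i)$. If $c_i\ge a_i$ this does not depend on its first coordinate, so it is a general simplex.

Put $b=4\max a_i$, and take $c_ia_i^2\ge b^3$. This needs only $O(\tau^{5/2})$ free points, and by enlarging one $c_i$ we use all of them. Two applications of Corollary \ref{cor:reshape} turn each simplex into one of the form $\Delta(\ast,b,b)$. These merge into a general $\Delta(\tau^3/b^2,b,b)$. Reshape it so that its last two entries are very general in $(4b,5b)$, apply Remark \ref{rem:gain}, and reshape into $\Delta(\tau,\tau,\tau)$. We obtain a nonzero form whose multiplicity at a point exceeds its degree, which is absurd.
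\end{proof}

\subsection{A box of width one}

Reshaping needs room in two directions. The following statement does not.

\begin{proposition}\label{prop:box}
Let $b\ge9$ be a function on $[0,1]^2$ that is affine on each of the triangles $T=\{i+k\le1\}$ and $T'=\{i+k\ge1\}$. Suppose that $N=6\int b$ is an integer. Then the polynomials
\[
\sum_{0\le i,k\le m}c_{ik}(y)\,x^is^k,\qquad \deg c_{ik}\le m\,b(i/m,k/m),
\]
do not admit $N$ general fat points.
\end{proposition}

\begin{proof}
Let $b_1,b_2$ be the values of $b$ at the common vertices of $T$ and $T'$, and let $b_3,b_3'$ be its values at their other vertices. Then $N=2b_1+2b_2+b_3+b_3'$. Choose $3\times3$ matrices $c,c'$ with irrational entries greater than $1$, such that
\begin{itemize}
\item $c+c'$ has integer entries;
\item the row sums of $c$ are $b_1-3,\ b_2,\ b_3+3$;
\item the column sums of $c'$ are $b_1-3,\ b_2,\ b_3'+3$.
\end{itemize}
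Modulo $\ZZ$ this prescribes the row and column sums of $c$, compatibly because $N\in\ZZ$. Take a very general solution and adjust the integer parts.

Put $s=\lambda x$, and apply Lemma \ref{lem:split} with $x$ in the role of $z$. For each pair $(p,q)$, place $\lfloor c_{pq}\rfloor$ general points at $\val x=1$, place $\lfloor c'_{pq}\rfloor$ at $\val x=0$, and place one at $\val x=c_{pq}-\lfloor c_{pq}\rfloor$. This uses $N$ points. If they are admitted, we obtain a nonzero polynomial supported on $mT$ or on $mT'$. The two cases are symmetric, so consider the first. Homogenize the polynomial as
\[
F=\sum_{|e|=m}a_e(y)u^e,\qquad\deg a_e\le e_1b_1+e_2b_2+e_3b_3 .
\]
After merging, we may assume that $F$ vanishes on nine rods of masses $c_{pq}$, along any curves through any points of the surface $u_3=0$. We centre them at distinct values of $y$.

For $p=1,2$, put the rods of row $p$ along the $p$th coordinate section. Such a rod, of mass $c$, forces $a_e$ to vanish to order $ce_p$.

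Put a rod of row $3$, of mass $c$ and centred say over $y=0$, along the curve $u=(\epsilon:0:y)$. Let $v=\epsilon u_3-yu_1$. In the basis $u_1,u_2,v$, the coefficient of $u_1^{e_1}u_2^{e_2}v^{e_3}$ has order at least $ce_1$. Substitute $yu_1=\epsilon u_3-v$. In the basis $v,u_2,u_3$, the coefficient of $v^{e_1}u_2^{e_2}u_3^{e_3}$ then has order at least $(c-1)e_3$. In the limit $\epsilon\to0$, therefore, $a_e$ has order at least $e_1+(c-1)e_3$.

The nine lower bounds add up to $e_1b_1+e_2b_2+e_3b_3$, and at least one of them is irrational. So every $a_e$ has more zeros than its degree, and $F=0$.
\end{proof}

\section{The cones of the blowup}\label{sec:main}

\subsection{Configurations}

Fix skew lines $L_0,L_\infty\subset\PP^3$. From now on a \emph{quadric} is a smooth quadric containing both, and a \emph{ruling} is a line meeting both. Rulings are the points of $L_0\times L_\infty$, and quadrics are its smooth curves of bidegree $(1,1)$. Hence two general quadrics share two rulings, and three general points of $\PP^3$ lie on a quadric.

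\begin{definition}
A \emph{configuration} is a collection of vanishing conditions of the following form.
\begin{enumerate}
\item[(a)] Multiplicity $m$ along a Brill--Noether curve $C$ of degree $d-e$ and genus $g$, and along $e\in\{0,1,2\}$ further lines, called \emph{loose}.
\item[(b)] For each of $r\ge0$ quadrics $Q_1,\dots,Q_r$, some fat points on $Q_i$ and at most one bead with face $Q_i$. In addition, some \emph{free} fat points of $\PP^3$.
\item[(c)] If $r\ge1$: the simplex $\Delta(\theta,1)$ with face $Q_r$ along each of two rulings $\ell_1,\ell_2\subset Q_r$ that meet $C$, where $0\le\theta<1$; and the four fat points $\ell_i\cap L_0$, $\ell_i\cap L_\infty$.
\item[(d)] At most $16$ \emph{auxiliary} beads, centred at distinct points of $(L_0\cup L_\infty)\setminus(\ell_1\cup\ell_2)$. Those of mass less than $1$ have face $Q_{r-1}$.
\end{enumerate}
A \emph{type} consists of the numerical data of a configuration and a real number $\tau$. Let $\mu$ be the total mass in (b) and (d). Put $\iota=1$ if $r\ge1$, and $\iota=\theta=0$ otherwise. The type is \emph{balanced} if
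\begin{equation}\label{eq:balance}
\tau^3=d(3\tau-4)+2(1-g+e)+\iota\big(6\theta(\tau-2)+4\big)+\mu .
\end{equation}
It is \emph{solvable} if the following holds. For a general choice of $Q_{r-1},Q_r,\ell_1,\ell_2$ and of the conditions (b) on $Q_r$, the auxiliary beads can be placed so that forms of degree $\lfloor m\tau\rfloor$ admit the configuration for every choice of the remaining data.
\end{definition}

If a quadric $Q_i$ with $i\le r-2$ carries at most three fat points and nothing else, we forget it and count these points as free.

\subsection{The inductive step}

A \emph{step} is specified by integers $n,\delta,\nu$ and $e'\in\{0,1,2\}$, by real numbers $\alpha\in(0,1]$ and $\lambda\ge0$, and by a set $I$ of indices $i\le r-2$. Put
\[
A=\tau-2,\qquad\gamma=2n+1-\delta,\qquad \mu^*=\lambda+3|I|+(\text{mass of the auxiliary beads}).
\]
The step removes the auxiliary beads, $\lceil\lambda\rceil$ free points, and three fat points from each $Q_i$ with $i\in I$. It adds a quadric $Q_{r+1}$ with $\delta-10$ fat points and a bead of mass $\lceil\lambda\rceil-\lambda$. The new type has $e'$ loose lines, and
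\[
\tau'=A,\qquad d'=d-e-2n-6,\qquad g'=g-\gamma-\nu+1,\qquad\theta'=1-\alpha .
\]
Its auxiliary beads are $10+2e$ fat points and two beads of mass $\theta$. Thus $\mu'=\mu-\mu^*+\delta+2e+2\theta$. If the old type is balanced, subtracting the two instances of \eqref{eq:balance} shows that the new one is balanced exactly when
\begin{equation}\label{eq:step}
\begin{split}
6A(A-n)={}&6d'-2(\nu+e')+\delta+\mu^*+e(3A+2)\\
&+(6A\alpha+12-12\alpha)+\iota(6A\theta+4-2\theta).
\end{split}
\end{equation}

A \emph{final step} is allowed when $g=e=0$ and $d=2n+4$. Here $\delta=2n+1$ and $d'=\nu=e'=0$, and the bracket containing $\alpha$ is omitted from \eqref{eq:step}. The new configuration has no parts (a), (c) or (d). Instead $Q_{r+1}$ carries all $\delta$ fat points, besides its bead, and there is a bead of mass $\theta$ with face $Q_r$ on each of the two rulings in $Q_r\cap Q_{r+1}$. Equation \eqref{eq:step} then says that the total mass is $A^3$. Solvability means that the general such configuration is admitted.

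\begin{proposition}\label{prop:step}
Put $\delta_0=2000$. Consider a solvable type with $\tau$ large, and a step satisfying \eqref{eq:step} with $\tau/5\le n\le3\tau/4$. Unless the step is final, assume that $\alpha=1/2$ if $e=1$, and that
\begin{gather*}
\delta_0\le\delta\le2n+1,\qquad 1\le\nu\le\gamma+1,\qquad 3(\nu-4)\le2n+16+3\delta,\\
\rho(d'-e',g')\ge16,\qquad d'\ge\nu+15 .
\end{gather*}
Then the new type is solvable.
\end{proposition}

The proof is given in Section \ref{sec:step}.

\subsection{The Nagata-type inequality}

\begin{theorem}\label{thm:nagata}
If $d$ is large and $\rho(d,g)\ge16$, then no nonzero form of degree at most $m\,\tau(d,g)$ has multiplicity $m$ along a general Brill--Noether curve of degree $d$ and genus $g$.
\end{theorem}

\begin{proof}
Suppose that such a form exists. Then the type with $r=e=\mu=0$ and $\tau=\tau_0:=\tau(d,g)$ is balanced and solvable. We perform steps until no curve is left. Below, $\tau,d,g,e$ denote the current values.

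Once $n$ is chosen, we always remove as much genus as is allowed:
\[
\gamma=\min\{g,\,2n+1-\delta_0\},\qquad
\nu=\min\Big\{g-\gamma+1,\ \Big\lfloor\frac{2n+16+3\delta}{3}\Big\rfloor+4\Big\}.
\]
If $g\ge10\tau$ and $e'=0$, then
\begin{equation}\label{eq:rho}
\rho(d'-e',g')=\rho(d-e,g)-(2n+24+3\delta)+3\nu\ge\rho(d-e,g)+2 .
\end{equation}
If $g<10\tau$, the inequality $\rho(d'-e',g')\ge16$ will be clear, because $d$ will have order $\tau^2$ as long as $g>0$, and order at least $\tau$ afterwards. When $n\ge0.6\tau$, the genus drops by at least $\tau$ or becomes $0$.

\emph{First stage.} As long as $d\ge0.3\tau^2$, take $\lambda=0$, and let $I$ consist of all $i\le r-2$ for which $Q_i$ has more than three points. We show inductively that \eqref{eq:step} can be solved with $0.6\tau\le n\le0.71\tau$.

Every quadric leaves at least one point behind. So after $j$ steps $j\le\mu\le\tau^3$. Since $\tau=\tau_0-2j$, the number $\tau$ stays large. A quadric created at the value $\tau_i$ has at most $1.43\tau_i$ points, so it is forgotten before $\tau$ reaches $\tau_i/25$. Hence only $O(\tau)$ quadrics are present, each with $O(\tau)$ points, and $\mu^*=O(\tau)$. Also $d\le\tau^2/3+O(\tau)$ by \eqref{eq:balance}. Equation \eqref{eq:step} reads
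\[
(6A-12)(n+\alpha)+\delta-2\nu-2e'=6A^2-6d+c,
\]
where $c=O(\tau)$ does not depend on $n,\alpha,e'$. The right side lies between $4\tau^2-O(\tau)$ and $4.2\tau^2+O(\tau)$. When $n$ increases by one, $\delta-2\nu$ increases by at most $4$, and it does not increase if $g\ge10\tau$. So there is a solution in the stated range with $e'\in\{0,2\}$, and with $e'=0$ if $g\ge10\tau$.

The first stage therefore ends at a large value $\tau=T$, with $d=0.3T^2-O(T)$. At that moment
\[
0.1T^3\le\mu\le3j+O(T^2),
\]
so $j\ge T^3/40$. If we had $g\ge10\tau$ at every step, then \eqref{eq:rho} would give $4d\ge\rho\ge2j$, which is false. Hence $g\le10T+20$.

\emph{Second stage.} Now take $\alpha=1/2$ and $I=\emptyset$, and define $\lambda$ by \eqref{eq:step}. In the first step choose $e'\in\{0,1\}$ so that $d'-e'$ is even, and afterwards take $e'=0$. Take $n=\lfloor0.68\tau\rfloor$ as long as $d>3\tau$. The genus becomes $0$ within a bounded number of steps. When $d\le3\tau$, finish in three steps with nearly equal values of $n$, the last step being final. These values lie between $\tau/5$ and $0.68\tau$.

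During this stage $d<0.3\tau^2$ and $d=0.3T^2-0.34(T^2-\tau^2)+O(T)$, so $\tau\ge T/3$. Equation \eqref{eq:step} gives $0.12\tau^2-O(\tau)\le\lambda\le6\tau^2$. There are enough free points, because $\mu\ge0.1\tau^3-O(\tau)$ while the mass that is not free is $O(T^2)$.

We reach a solvable type with no curves and with total mass $\tau^3$. It has $O(\tau)$ quadrics, each with $O(\tau)$ points. The two beads on $Q_r\cap Q_{r+1}$ can be centred at general points. Every quadric, including these two, can then be passed through one further general point, at which we centre its bead or one of its fat points. This contradicts Corollary \ref{cor:points}.
\end{proof}

The bound on $d$ does not depend on $m$. Letting $m$ vary gives Theorem \ref{thm:A}.

\subsection{Nef, movable and effective cones}\label{sub:cones}

\begin{theorem}\label{thm:cones}
Let $C$ be as in Theorem \ref{thm:A}, let $X$ be the blowup along $C$, and put $\tau=\tau(d,g)$. Then $\Nef(X)=\Movb(X)=\langle H,\tau H-E\rangle$ and $\Effb(X)=\langle E,\tau H-E\rangle$. No positive multiple of $\tau H-E$ is effective, and $X$ is not a Mori Dream Space.
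\end{theorem}

\begin{proof}
By Theorem \ref{thm:A}, the class $\tau H-E$ is not big and has no effective multiple. We show that it is nef.

By Theorem \ref{thm:larson}(1), $N_C$ is semistable of slope $2d+g-1$. Let $k\gg0$ and $m=\lceil k/\tau\rceil$. For $j<m$, the bundle $\operatorname{Sym}^jN_C^\vee(k)$ is semistable of slope greater than $2g-2$, so it has no $H^1$. It follows that, for $j\le m$, we have $H^1((\OO/\II_C^j)(k))=0$, and the map
\[
H^0\big((\OO/\II_C^m)(k)\big)\to H^0\big((\OO/\II_C^j)(k)\big)
\]
is surjective. Hence $\II_C^j(k)$ has no $H^2$ or $H^3$, and
\[
h^1(\II_C^j(k))\le h^1(\II_C^m(k))=-\chi(X,kH-mE)=O(k^2).
\]
The first equality is Theorem \ref{thm:A}, and the second holds because $(\tau H-E)^3=0$.

Thus the asymptotic cohomology functions $\widehat h^{\,i}$ with $i>0$ vanish on the interior of $\langle H,\tau H-E\rangle$. By \cite{dFKL}, a class is ample if these functions vanish in a neighbourhood of it. So $\tau H-E$ is nef. Being nef and not big, it bounds all three cones. Their other rays come from the contraction $X\to\PP^3$. On a Mori Dream Space the nef cone is spanned by semiample divisors, so $X$ is not one.
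\end{proof}

\begin{corollary}\label{cor:invariants}
For such a curve, the Seshadri constant in the sense of \cite{Pa} is $1/\tau$. The Waldschmidt constant and $\lim\operatorname{reg}(\II_C^m)/m$ both equal $\tau$, and the symbolic Rees algebra is not finitely generated. For each $g$, the number $\tau$ has degree $3$ over $\QQ$ for all but finitely many $d$.
\end{corollary}

\begin{proof}
The asymptotic regularity equals the nef threshold by \cite{CEL}. If the symbolic Rees algebra were finitely generated, some surface would attain the Waldschmidt constant. Finally, an integer root $t$ of the cubic satisfies $d(3t-4)=t^3+2g-2$, so $3t-4$ divides $54g+10$. This leaves finitely many $t$, and each determines $d$.
\end{proof}

\section{Degeneration into a quadric}\label{sec:step}

We now prove Proposition \ref{prop:step}. Fix general $Q_{r-1},Q_r,\ell_1,\ell_2$ and general conditions on $Q_r$, together with auxiliary beads as in the definition of solvability. Let $Q=Q_{r+1}$ be a general quadric through $\ell_1,\ell_2$. If $r=0$, everything involving the $\ell_i$ is omitted. Write $Q=\PP^1_x\times\PP^1_y$, so that $L_\xi=\{x=\xi\}$ and the rulings are the lines $y=\text{const}$.

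\subsection{A reducible curve}

A \emph{graph of degree $k$} is a smooth curve of bidegree $(1,k)$ on $Q$. Any $2k+1$ of its points impose independent conditions on $|\OO(1,k)|$. Consider the following data:
\begin{itemize}
\item rulings $\ell'_1,\dots,\ell'_{2+e}$ of $Q$;
\item a graph $Z_1$ of degree $n-3$ through the points $\ell'_j\cap L_0$;
\item a set $D$ of $\delta$ points of $Z_1$, with a subset $D_0\subset L_0$ of ten points;
\item a set $\Gamma$ of $\nu+e'$ points of $Q$, and points $q_i\in\ell_i$;
\item a graph $Z_2$ of degree $n+5$ through $D$, $\Gamma$, the $q_i$ and the points $\ell'_j\cap L_\infty$.
\end{itemize}
In a final step there are no $\ell'_j$, the sets $D_0$ and $\Gamma$ are empty, and both graphs have degree $n+1$.

Apart from $D_0$, at most $2n-5$ points are imposed on $Z_1$. At most $2n+10$ are imposed on $Z_2$. In a final step the numbers are $2n+1$ and $2n+3$. So the data form an irreducible family with two properties.
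\begin{enumerate}
\item[(G1)] The rulings $\ell'_j$ and the points of $D\setminus D_0$, $\Gamma$ and $\{q_1,q_2\}$ can be deformed independently. The last two sets can be deformed while $Z_1$, $D$ and the $\ell'_j$ stay fixed.
\item[(G2)] Besides the $\ell_j'$, a bounded number of the points, including $D_0$, can be prescribed arbitrarily on distinct rulings. By Bertini, general graphs $Z_1,Z_2$ through them meet transversally, in $2n+2$ points.
\end{enumerate}

Take general data. Put $Z=Z_1\cup Z_2$, and let $Y\to Z$ be the partial normalization at $D$. It is connected, of genus $\gamma$ and degree $2n+4$. Let $C'$ be a general Brill--Noether curve of degree $d'-e'$ and genus $g'$ through $\nu$ points of $\Gamma$ and through points $p_1\in\ell'_1$ and $p_2\in\ell'_2$. Pass a general line through each of the other $e'$ points of $\Gamma$. By Theorem \ref{thm:larson}, $C'$ and these lines meet $Q$ in $2d'$ general points, which we call \emph{crossings}.

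Glue $C'$ and the $e'$ lines to $Y$ at $\Gamma$, and glue $\ell'_1,\ell'_2$ to $C'$ at $p_1,p_2$. The result is a stable map of degree $d-e$ and genus $g$. It is a Brill--Noether curve by Lemma \ref{lem:glue}, for the following reasons. Since $H^1(\OO_Y(1))=0$, the curve $Y$ is Brill--Noether, with $\rho(Y)+15=2n+16+3\delta$. The bundle $N_Y(-\Gamma)$ is an extension of $\OO_Y(2)(-\Gamma)$ by $\omega_Y(2)(-\Gamma)$. Neither has $H^1$, as one sees from their degrees on the two rational components. In a final step the curve is just $Y$.

This curve plays the role of $C$, and it meets $\ell_i$ at $Z_1\cap\ell_i$. The lines $\ell'_j$ with $j>2$ play the role of the loose lines.

\subsection{Moving off the quadric}

Let $\zeta$ be the equation of $Z$ in $Q$, and let $P_0,P_1$ be general forms of degree $n$ in $y$. Choose forms $B_0,B_1$ of bidegree $(2,n+2)$ with
\[
B_0P_1-B_1P_0=\zeta .
\]
We may add $h\cdot(P_0,P_1)$ to $B=(B_0,B_1)$, for any $h$ of bidegree $(2,2)$. In this way we arrange that $B|_{\ell_i}$ is $\zeta|_{\ell_i}$ times a constant vector, whose direction $s_i\in\PP^1$ is general. We take $B$ general subject to these conditions. On $Z$, the section $\varphi=B_0/P_0=B_1/P_1$ of $N_Q|_Z=\OO_Z(2,2)$ vanishes at the four points of $Z\cap(\ell_1\cup\ell_2)$.

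Consider the deformations of $Z$ in $\PP^3$ that preserve all nodes, the incidences at $\Gamma$, and the four incidences with $\ell_1,\ell_2$. They are governed by a sheaf $N'$ with
\[
0\to\OO_{Z_1}(Z_1)\oplus\OO_{Z_2}(Z_2-\Gamma)\to N'\to\OO_Z(2,2-2\iota)\to0 .
\]
Neither outer term has $H^1$. Hence there is such a deformation $Z_t$ over $\CC[[t]]$ on which $z=t\varphi+O(t^2)$, where $z$ is the equation of $Q$.

Put $\alpha_1=\alpha_2=\alpha$, and $\alpha_j=1$ for $j>2$. Put $w_j=\alpha_j$ if $\alpha_j<1$, and choose $w_j\in(1-1/m,1)$ otherwise. For $j=1,2$, take the $K$-point of $C'$ near $p_j$ with $z=t^{w_j}$. For $j>2$, take a point with $z=t^{w_j}$ that reduces to a general point of $\ell'_j$. Through each such point there is a line that reduces to $\ell'_j$ and meets both components of $Z_t$. This follows from Hensel's lemma, since $Q$ has distinct tangent planes at the two points of $Z\cap\ell'_j$. At the general point of this line, $\val z=w_j$.

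Next place the points that the step removes. For $i\in I$, let two points of $Q_i$ reduce to one ruling of $Q_i\cap Q$, and the third to the other ruling. Give these points, and $\lfloor\lambda\rfloor$ free points, general coordinates with $\val z=1$. If $\lambda\notin\ZZ$, put one more free point at $\val z=\lambda-\lfloor\lambda\rfloor$. All other data are general and constant.

We now have a configuration over $K$, and its curve is still Brill--Noether by Lemma \ref{lem:glue}. We keep the names $D$, $q_i$ and $Z\cap\ell_j'$ for the deformed points.

\begin{lemma}\label{lem:embedded}
Some nonzero form $f$ of degree $\lfloor m\tau\rfloor$ over $K$ vanishes on this configuration and has two further properties. It has multiplicity at least $2m$ at $D$ and at the points $Z\cap\ell'_j$. It has order at least $2m$ on the bead of mass $\theta$ at $q_i$ with face $Q_r$.
\end{lemma}

\begin{proof}
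Deform the curve and the loose lines to general ones over $K[[\epsilon]]$, using $\operatorname{PGL}_4$ to keep the two marked points on $\ell_1,\ell_2$. Let $f$ be a limit of the forms given by solvability. At each of the listed points, two branches that are disjoint for $\epsilon\ne0$ meet with distinct tangents. In suitable coordinates they are $u=v=0$ and $x=v-\psi(\epsilon)=0$, with $\psi\ne0$. At $q_i$ we take $u$ to be the equation of $Q_r$.

The four equations form a regular sequence. So the intersection of the two ideals of conditions is their product. At $\epsilon=0$, each factor has order at least $m$ on the simplex in question.
\end{proof}

\subsection{The two alternatives}

Apply Lemma \ref{lem:split} to $f$, in the polynomial coordinates $x,y,z$ of an affine chart in which $Q$ is a paraboloid. The numbers $v_r(f)$ do not depend on the chart. Along the lines reducing to $\ell'_j$, apply the lemma for general fixed $x$.

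\emph{In the first case}, the reduction of $f$ is $z^mf'$, with $\deg f'=\lfloor mA\rfloor$. By Lemmas \ref{lem:split} and \ref{lem:embedded}, $f'$ vanishes on:
\begin{itemize}
\item $C'$, the $e'$ lines, and all conditions (b) that were not removed;
\item $\Delta(1-\alpha,1)$ along $\ell'_1$ and $\ell'_2$, and a bead of mass $\lceil\lambda\rceil-\lambda$, all with face $Q$;
\item the fat points of $D$, and the fat points $\ell'_j\cap L_0$ and $\ell'_j\cap L_\infty$;
\item the beads of mass $\theta$ at $q_1,q_2$ with face $Q_r$.
\end{itemize}
These conditions involve neither $Z_2$ nor the old auxiliary beads. Suppose that this case occurs for general choices. By (G1) and closedness, the conditions are then admitted for general $Z_1,D,\ell'_j$ and for all choices of the $q_i$, of $C'$ meeting $\ell'_1,\ell'_2$, and of the remaining data. Moreover $D\setminus D_0$ is a general subset of $Q$.

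For a final step this is the assertion of Proposition \ref{prop:step}. Otherwise move $q_i$ to $\ell_i\cap L_0$. As auxiliary beads take these two beads, the points of $D_0$, and the points on the $\ell'_j$ with $j>2$. The new type is then solvable.

\emph{In the second case}, put $z=t\sigma$. The reduction is a nonzero polynomial $F=\sum_{k\le m}f_k\sigma^k$, where $f_k$ has degree $\lfloor m\tau\rfloor-2k$ in each of $x$ and $y$. It has multiplicity $m$ along the curve $\zeta=\sigma-\varphi=0$. So locally
\begin{equation}\label{eq:local}
F=\sum_{k=0}^m c_k(x,y)\,(\sigma-\varphi)^k\zeta^{m-k}.
\end{equation}
The two expressions $S_i=\sigma P_i-B_i$ locally generate the same $\OO_Q$-module as $\sigma-\varphi$ and $\zeta$. Hence $F$ is a form of degree $m$ in $S_0,S_1$. Put $s=S_0/S_1$ and $\beta=A-n$. We regard $F$ as a form on
\[
\PP^1_x\times\PP^1_y\times\PP^1_s\quad\text{of degree at most }(mA,\ m\beta,\ m).
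\]
The change from $\sigma$ to $s$ is an isomorphism over $Q\setminus Z$. It takes $\sigma=0$ to $s=B_0/B_1$, and $\sigma=\infty$ to the surface $\Sigma=\{s=R(y)\}$, where $R=P_0/P_1$. We call $s$ the \emph{height}, and the fibres over $Q$ \emph{vertical lines}. Vanishing on a vertical line means having multiplicity $m$ along it.

\begin{lemma}\label{lem:layer}
The form $F$ vanishes on:
\begin{enumerate}
\item the vertical lines over the crossings outside $\Gamma$, and over $\ell'_j\cap L_0$ and $\ell'_j\cap L_\infty$;
\item the fat points of $\Sigma$ over $D\cup\Gamma$;
\item $\Delta(\alpha_j,1)$, with face $\Sigma$, along the line of $\Sigma$ over $\ell'_j$;
\item beads of total mass $\mu^*$: the auxiliary beads on $\sigma=0$, the removed fat points at general heights, and a bead of mass $\lambda-\lfloor\lambda\rfloor$ with face $\Sigma$;
\item for $\ell_i=\{y=y_i\}$, the simplex $\Delta(\theta,1)$ with face $y=y_i$, both along the line $\tilde\ell_i=\{y=y_i,\,s=s_i\}$ and along the vertical line over $q_i$;
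\item the rods of mass $1/(1-\theta)$ along $\tilde\ell_i$, centred at $x=0$ and at $x=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
A curve transverse to $Q$ reduces to a vertical line. At a point of $\Gamma$ this says that $c_k$ in \eqref{eq:local} has multiplicity at least $k$. Multiplicity $2m$ at a point of $D$, where $\zeta$ has multiplicity $2$, says the same. This is (2). Multiplicity $2m$ at a smooth point of $Z$ says that every $c_k$ has multiplicity at least $m$, which completes (1). The same computation with weights gives the vertical condition in (5).

Statements (3), (4) and the rest of (5) follow from Lemma \ref{lem:split} and by reduction. Here we use that $Q_r$ is generically transverse to $Q$ along $\ell_i$. Likewise $Q_{r-1}$ is transverse to $Q$ at the auxiliary beads, so their faces become $x=0$ or $x=\infty$.

For (6), choose formal coordinates at $\ell_i\cap L_0$ in which $Q=\{z=0\}$, $Q_r=\{z=xy\}$ and $\ell_i=\{y=z=0\}$. Put $w=z/xy$, and write $f=\sum x^ay^bf_{ab}(w)$. By the conditions (c), $f_{ab}$ involves only powers $(1-w)^k$ with
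\[
\frac{\theta(m-b)}{1-\theta}\le k\le a+b-m .
\]
The degree of the reduction of $f_{ab}(tw)$ is at most the number of roots of $f_{ab}$ other than $1$. So a monomial $x^{a-k}y^{b-k}\sigma^k$ of $F$ satisfies $k\le a+b-m-\theta(m-b)/(1-\theta)$. This is the inequality $(1-\theta)(a-k)+b\ge m$, as claimed. The same argument applies at $\ell_i\cap L_\infty$.
\end{proof}

\subsection{Excluding the second alternative}

The following statement completes the proof of Proposition \ref{prop:step}.

\begin{proposition}\label{prop:layer}
For general choices, forms of degree at most $(mA,m\beta,m)$ do not admit the conditions of Lemma \ref{lem:layer}.
\end{proposition}

\begin{proof}
Suppose that they do. We may then specialize the data, the crossings and $R$ at will. We cut off three boxes of width one, at $x=0,1,\infty$, and show that neither a box nor the remainder carries a nonzero form.

We use the following limit. Replace $R$ by a constant plus a sum of terms $\epsilon c_p/(y-y_p+\epsilon)$, and let $\epsilon\to0$. The point of $\Sigma$ over $y_p$ acquires a height that we choose freely through $c_p$. Near that point, $\Sigma$ tends to the surface $y=y_p$. We call this \emph{straightening $\Sigma$ at $y_p$}. Each term uses one unit of the degree $n$ of $R$.

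\smallskip
\emph{Step 1: distributing the conditions.}
By Lemma \ref{lem:merge}(2), the three points coming from each $Q_i$ can be replaced by a general vertical line. Indeed $Q_i$ is general, so the two rulings that carry these points are general. Do the same with the free points, three at a time. Move the remaining free points, of which there are at most two, and the bead of mass $\lambda-\lfloor\lambda\rfloor$ to $x=0$. Move $p_1,p_2,q_1,q_2$ to $x=1$.

For $\xi\in\{0,1,\infty\}$, let $h_\xi(i,k)$ be the sum of the following functions on $[0,1]^2$. The beads in the last row are the auxiliary beads, those just moved to $x=0$, and the fat points over $D_0$. There are at most $29$ of them.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l}
\text{one summand for each}&\text{function}&6\int\\ \hline
\ell'_j,\text{ if }\xi\ne1\text{ or }j\le2&1-i+\alpha_j(i+k-1)_+&3+\alpha_j\\
\ell'_j,\text{ if }\xi=1\text{ and }j>2&k&3\\
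\ell_1,\ell_2,\text{ if }\xi\ne1&\theta(1-k)+(1-\theta)(1-i-k)_+&1+2\theta\\
\ell_1,\ell_2,\text{ if }\xi=1&\theta k+\theta(1-i-k)_+&4\theta\\
\text{bead of mass $c$ on }x=\xi&(1+c)(1-i-k)_+&1+c
\end{array}
\]
Assign to $\xi$ one point of $D\setminus D_0$ for each bead in the last row, and $N_\xi$ further points of $D\setminus D_0$. Take $N_1=N_\infty=600$. Choose $N_0\in\{600,601,602\}$ so that the number of unassigned points in $(D\setminus D_0)\cup\Gamma$ is divisible by $3$. There are enough points because $\delta\ge\delta_0$. Using (G2), specialize the assigned points to $x=\xi$.

Define a real number $\Lambda_\xi$ by
\[
6\beta=3\Lambda_\xi+6\textstyle\int h_\xi+N_\xi .
\]
By \eqref{eq:step}, the number of general vertical lines has order $\tau^2$, whereas $\Lambda_\xi=2\beta+O(1)$.

Now pass to $K$. Write $x=\xi+tx'$, or $1/x=tx'$ when $\xi=\infty$. Using (G1), give the points assigned to $\xi$ general coordinates $x'$. Do the same for $\lfloor\Lambda_\xi\rfloor$ of the general vertical lines. If $\Lambda_\xi\notin\ZZ$, put one more vertical line at $\val(tx')=\Lambda_\xi-\lfloor\Lambda_\xi\rfloor$. Apply Lemma \ref{lem:split} at each of the three values of $\xi$.

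\smallskip
\emph{Step 2: the boxes.}
Suppose that case (2) of Lemma \ref{lem:split} occurs for some $\xi$. We obtain a nonzero polynomial
\[
\sum_{0\le i,k\le m}c_{ik}(y)\,x'^{\,i}s^k,\qquad\deg c_{ik}\le m\beta .
\]
It satisfies the conditions along the lines over $\ell_i$ and $\ell'_j$, and the conditions centred on $x=\xi$. It also vanishes on the assigned points, and on vertical conditions of total mass $\Lambda_\xi$.

We claim that, for given $R$ and given positions in $Q$ of these conditions, the heights of the auxiliary beads and of the $\tilde\ell_i$ are general. For $\xi=1$ only $s_1,s_2$ are involved. Take $\xi=0$, the case $\xi=\infty$ being symmetric. Here only boundedly many points of $Z_1,Z_2$ are prescribed, so $\zeta(0,y)$ is a general polynomial with boundedly many prescribed zeros. We may also add to $B(0,y)$ any quadratic multiple of $(P_0,P_1)$. Hence $B(0,y)$ is general among the pairs for which $B_0P_1-B_1P_0$ has those zeros. Its values at boundedly many other points are therefore independent, which proves the claim.

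Straighten $\Sigma$ at all the values of $y$ that occur on it in this box. All heights are then at our disposal. Choose them, and the coordinate $s$, as follows.
\begin{itemize}
\item Put the lines over the $\ell'_j$ at height $\infty$. If such a line, over $y=y'_j$, meets a vertical line at $x'=0$, then the coefficient of $x'^{\,i}$ is divisible by $(y-y'_j)^{m-i}$. Before straightening, the quotient has order at least $i$ on $\Delta(\alpha_j,1)$. This persists in the limit, where the face is $y=y'_j$. So $c_{ik}$ vanishes at $y'_j$ to order at least $m-i+\alpha_j(i+k-m)_+$. If there is no such vertical line, then $\alpha_j=1$ and the order is at least $k$.
\item If $\xi\ne1$, put $\tilde\ell_1,\tilde\ell_2$ at height $0$. By Lemma \ref{lem:layer}(5) and (6), the order of $c_{ik}$ at $y_1$ and at $y_2$ is at least $\max\{\theta(m-k),\,m-k-(1-\theta)i\}$.
\item If $\xi=1$, put $\tilde\ell_1,\tilde\ell_2$ at height $\infty$. The order is then at least $\max\{\theta k,\,\theta(m-i)\}$.
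\item Put each bead at height $0$, and merge it with its assigned point into a rod along $x'=s=0$. For a bead of mass $c$ this gives order at least $(1+c)(m-i-k)_+$.
\end{itemize}
These are the functions in the table, scaled by $m$.

Move $a=\lfloor\Lambda_\xi/2\rfloor$ vertical lines to $x'=0$, and merge the other vertical conditions along $x'=\infty$. All conditions but $N_\xi$ general fat points are now orders of vanishing of the $c_{ik}$, at distinct values of $y$. Let these values tend to infinity. We obtain a nonzero polynomial as in Proposition \ref{prop:box}, with
\[
b=\beta-h_\xi-a(1-i)-(\Lambda_\xi-a)i .
\]
This function satisfies $6\int b=N_\xi$. It has mean at least $100$ and oscillation at most $70$, so $b\ge9$. This contradicts Proposition \ref{prop:box}.

\smallskip
\emph{Step 3: the remainder.}
Hence case (1) of Lemma \ref{lem:split} occurs at all three values of $\xi$. Dividing by the three $m$th powers leaves a nonzero form of degree at most $(m(A-3),m\beta,m)$. It vanishes on the unassigned points and on the unused general vertical lines. It vanishes on a vertical bead of mass $\lceil\Lambda_\xi\rceil-\Lambda_\xi$ over a general point of each line $x=\xi$. It also satisfies the conditions along the lines over $\ell_i$ and $\ell'_j$.

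By (G1), the unassigned points lie over general points of $Q$. Divide them into triples. Let the $l$th triple tend to a general point $(x_l,y_l)$ at speed $\epsilon$, and replace $R$ by a constant plus the terms $\epsilon/(y-y_l)$. The three heights in each triple then have distinct limits. By Lemma \ref{lem:merge}(2), each triple becomes a general vertical line. At the same time, straighten $\Sigma$ at the $\ell'_j$. This uses degree at most $(\delta+\nu+e')/3+4\le n$.

Put $\omega=\theta+\alpha+e/2$, with $\alpha=0$ in a final step. The weights $\theta,\theta,\alpha_1,\dots,\alpha_{2+e}$ split into two groups, each of sum $\omega$. This is where we use that $\alpha=1/2$ if $e=1$. Put the lines of one group at height $0$ and those of the other at height $\infty$. The coefficient of $s^k$ is then divisible by a polynomial in $y$ of degree at least $\omega(m-k)+\omega k=\omega m$. Dividing a nonzero coefficient by this factor, we obtain a nonzero form on $Q$ of bidegree at most
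\[
\big(m(A-3),\ m(\beta-\omega)\big).
\]
It vanishes on general fat points and on at most three beads. Let $W$ be their total mass.

To compute $W$, note that the first four rows of the table, summed over $\xi$, contribute
\[
(18+6\alpha)+11e+\iota(4+16\theta).
\]
We began with $2d'-\nu-e'-2$ general vertical lines, and with fat points and beads of total mass $\delta+\nu+e'+\mu^*$. Therefore
\begin{align*}
3W+18\beta={}&3(2d'-\nu-e'-2)+\delta+\nu+e'+\mu^*\\
&+(18+6\alpha)+11e+\iota(4+16\theta).
\end{align*}
In a final step the terms $-2$ and $18+6\alpha$ are absent. In both cases, \eqref{eq:step} shows that the right side equals $6A\beta-6(A-3)\omega$. So
\[
W=2(A-3)(\beta-\omega).
\]
The centres of the beads are general, by the action of $\operatorname{PGL}_2$ on $x$. We can therefore merge everything into a general rod of mass $W$. Since $A-3\ge\beta-\omega\ge40$, this contradicts Corollary \ref{cor:rectangle}.
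\end{proof}

\end{document}
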